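\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mC}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Small-time exact controllability with analytic potentials]{Small-time global exact controllability of the bilinear Schr\"odinger equation with the potentials $\cos x$ and $\sin x$}
\author{Claude}
\date{Autonomous unpublished manuscript}

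\begin{document}

\begin{abstract}
We prove that the Schr\"odinger equation on the circle, controlled only through the potentials $\cos x$ and $\sin x$, is globally exactly controllable in arbitrarily small time. For $1<s<2$, the controls are Gevrey functions of order $s$, and the states are the functions whose Fourier coefficients decay like $\exp(-c|k|^{2/s})$. The unit sphere of this space is exactly the reachable set, from each of its points and at each positive time. In particular, any two normalized trigonometric polynomials can be joined exactly in any time. The bound $s<2$ is optimal. The proof traps the particle in a well of geometrically increasing depth and removes one band of energies of the error at each depth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}
On the circle $\T=\R/2\pi\Z$, consider the control system
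\be\label{sys}
\left\{\begin{array}{cl}
i\psi_t=-\psi_{xx}+\big(u_1(t)\cos x+u_2(t)\sin x\big)\psi & \mbox{in }(0,T)\times\T,\\[4pt]
\psi(0)=\psi_0 & \mbox{in }\T,
\end{array}\right.
\ee
with a {\it real} control $u=(u_1,u_2)$. It describes a polar molecule rotating in a plane under a uniform electric field. We equip $\T$ with the measure $dx/2\pi$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar product of $L^2(\T)$, and $\hat f(k)$ for the Fourier coefficients of $f$.

For a particle in an interval, with dipolar moment $\mu$ and Dirichlet eigenfunctions $\varphi_k$, local exact controllability \cite{BL10} and rapid stabilization \cite{CGM18,Ng24} hold under the condition
\be\label{cond-BL}
|\langle\mu\varphi_1,\varphi_k\rangle|\ge c\,k^{-3}\quad\mbox{for }k\ge1 .
\ee
Such a slow decay is produced by the walls, and nothing similar holds for \eqref{sys}. Its linearization at the ground state $\psi=1$ moves only the modes $k=\pm1$. Moreover, the control operators are bounded on every Sobolev space, so the theorem of Ball, Marsden, and Slemrod \cite{BMS82} excludes exact controllability in all these spaces. The small-time results known for \eqref{sys} are approximate \cite{DN,BP,Ne26}. Exact controllability was obtained in \cite{Ne26} after adding two non-smooth control potentials.

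We show that no additional potential is needed, and we identify the state space. For $s>1$, set
$$
\cG^s=\Big\{f\in L^2(\T);\ |\hat f(k)|\le Ce^{-c|k|^{2/s}}\mbox{ on $\Z$ for some }C,c>0\Big\}.
$$
This space contains the trigonometric polynomials, so it is dense in every Sobolev space. A smooth function $u$ on $\R$ is {\it Gevrey of order $s$} if $\|u^{(n)}\|_{L^\infty}\le C^{n+1}(n!)^s$ for some $C$ and all $n\ge 0$. Let $\cU^s_T$ be the set of such functions with values in $\R^2$ which vanish outside $[0,T]$.

\begin{theorem}\label{thm1}
Let $1<s<2$ and $T>0$, and let $\psi_0\in\cG^s$ with $\|\psi_0\|=1$. Then
$$
\Big\{\psi(T);\ \psi\mbox{ solves \eqref{sys} with }u\in\cU^s_T\Big\}=\Big\{\psi_1\in\cG^s;\ \|\psi_1\|=1\Big\}.
$$
\end{theorem}

Thus \eqref{sys} preserves $\cG^s$ and is globally exactly controllable there in every positive time, global phase included.

\begin{remark}
The conclusion fails for $s\ge2$, even if all integrable controls and all times are allowed. Take $\psi_0=1$ and $M=\|u\|_{L^1}$. The $n$-th term of the Dyson series is a trigonometric polynomial of degree at most $n$ and of norm at most $M^n/n!$. Hence $|\hat\psi(T,k)|\le e^MM^{|k|}/|k|!$, and no state with coefficients $Ce^{-|k|}$ is reachable.
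\end{remark}

Theorem \ref{thm1} has a consequence in every dimension. Given a finite set $\cI\subset\Z^d\setminus\{0\}$, consider
\be\label{sys-d}
i\psi_t=-\Delta\psi+\sum_{b\in\cI}\big(u_{b,1}(t)\cos (b\cdot x)+u_{b,2}(t)\sin (b\cdot x)\big)\psi\quad\mbox{in }(0,T)\times\T^d .
\ee

\begin{theorem}\label{thm2}
Let $1<s<2$, $T>0$, and $k,l\in\Z^d$. There are controls $u_b\in\cU^s_T$ which steer \eqref{sys-d} from $e^{ik\cdot x}$ exactly to $e^{il\cdot x}$ at time $T$ if and only if $l-k$ belongs to the group generated by $\cI$.
\end{theorem}

For the linear equation, this turns the approximate transfer between eigenstates of Duca and Nersesyan \cite[Theorem B]{DN} into an exact one.

\begin{remark}
We do not estimate the size of the controls. We also do not treat general states on $\T^d$ for $d\ge2$, nor equations which are nonlinear in $\psi$.
\end{remark}

\subsection{Ideas of the proof}
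In a constant field of strength $A$, the Hamiltonian is, up to a constant, the pendulum operator $H_A=-\partial_x^2+A(1-\cos x)$. Its ground state $\phi_A$ is coupled to every excited state, although very weakly. A Newton scheme with Gevrey controls then gives local exact controllability to $\phi_A$ in small time. For a fixed $A$, however, the error has to be small for a weight which grows {\it faster than exponentially} in the index of the mode. The large and fast controls which are needed for global motions make the error small only for {\it exponential} weights (Section \ref{sect-approx}). The main task is to close this gap.

We do so by letting $A$ vary. The levels of energy at most $A$ are coupled to $\phi_A$ with strength at least $e^{-C\sqrt A}$, with $C$ independent of $A$ (Proposition \ref{pro-coupling}). So the modes of index about $k$ cost only $e^{Ck}$ if they are treated in a well of depth about $k^2$. We split the error into bands of energies $(A_{j-1},A_j]$, where $(A_j)$ is a geometric sequence, and we remove the $j$-th band at depth $A_j$. The well is deepened in time $O(A_j^{-\delta})$, for some $\delta>0$, by a control which maps ground state to ground state {\it exactly}. Meanwhile, the $j$-th band is amplified by at most $e^{C\sqrt{A_j}}$ in the relevant norm. The total time is $O(A_0^{-\delta})$. For a state in $\cG^s$ the process stops after finitely many steps, so the control is smooth up to the final time.

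Several tools come from earlier works. Constant reference fields and slow deformations between them were used by Beauchard and Coron \cite{B05,BC06}. Iteration on shrinking time intervals, based on a small-time cost, is the method of \cite{LR95,CN17,Ng24}. Its quadratic version for bilinear parabolic equations is in \cite{ACU22}; see also \cite{Ma26}. As in \cite{Ng24}, the cost is estimated by the multiplier method of \cite{TT07}. Lemma \ref{lem-adiabatic} is a version, uniform in $A$, of the exponential adiabatic estimates of \cite{JP91,Nen93}. Applying a local theorem to successive truncations of the data is reminiscent of Moser's approximation method \cite{Mo66}. Lemma \ref{lem-saturation} adapts to entire functions the saturation argument of \cite{DN}, which goes back to \cite{AS05}.

\subsection{Previous related results}
On an interval, local exact controllability was first proved in \cite{B05}, and then under \eqref{cond-BL} in \cite{BL10}. Global results in large time are given in \cite{Ne10,MN15}. Nguyen \cite{Ng24} proved local rapid stabilization of the bilinear system and finite-time stabilization of its linearization. Controllability in large time does not imply controllability in small time: positive minimal times occur for small controls in \cite{Co06}, and for unrestricted controls in \cite{BCT14}.

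For \eqref{sys}, approximate controllability in large time is due to Boscain, Caponigro, Chambrion, and Sigalotti \cite{BCCS12}. Exact control of finite-dimensional projections of bilinear Schr\"odinger equations is studied in \cite{CS18}. Exact transfers between finite superpositions of eigenstates are obtained in \cite{BBR10} along trajectories which stay in finite-dimensional subspaces. The potentials of \eqref{sys} preserve no nonzero finite-dimensional subspace. Approximate controllability in small time was proved between eigenstates by Duca and Nersesyan \cite{DN}, and between arbitrary states of $L^2$ by Beauchard and Pozzoli \cite{BP}. We use the latter result.

The closest work is that of Nersesyan \cite{Ne26}. With the potentials $1,\cos x,\sin x$, he proves approximate controllability in Sobolev spaces in any time. After adding the potentials $\sum n^{-2}\cos nx$ and $\sum n^{-2}\sin nx$, which satisfy an analogue of \eqref{cond-BL}, he obtains global exact controllability in $H^2$ in any time. His results cover nonlinear equations and rougher states, while Theorem \ref{thm1} uses only the two potentials of the physical model. We know of no earlier global exact controllability result in small time with finitely many smooth potentials on a manifold without boundary.

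\subsection{The organization of the paper}
Section \ref{sect-pre} introduces the norms and proves the propagation estimates. Section \ref{sect-pend} contains the spectral estimates for $H_A$. Section \ref{sect-local} gives the local result and the exact deepening of the well. The iteration over the bands is carried out in Section \ref{sect-cascade}. Section \ref{sect-approx} deals with approximate controllability for exponential weights. The theorems are proved in Section \ref{sect-proof}, and Appendix \ref{sect-app} treats a moment problem.

\section{Preliminaries}\label{sect-pre}

From now on, $s\in(1,2)$ is fixed and $\sigma=1/s\in(1/2,1)$. For $A\ge0$ and $v\in\R^2$, set
$$
W=1-\cos x,\qquad H_A=-\partial_x^2+AW,\qquad B(v)=v_1W+v_2\sin x .
$$
Then $|B(v)|\le2|v|$, where $|v|=|v_1|+|v_2|$. Until the end of the proof of Theorem \ref{thm1}, we work with
\be\label{sys-W}
i\psi_t=-\psi_{xx}+B(u(t))\psi .
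\ee
Multiplying a solution by $\exp(i\int_0^tu_1)$ gives a solution of \eqref{sys} with the control $(-u_1,u_2)$.

A {\it control from $A$ to $A'$ of duration $T$} is a function $u:\R\to\R^2$, Gevrey of order $s$, which equals $(A,0)$ for $t\le0$ and $(A',0)$ for $t\ge T$. Its propagator from time $0$ to time $T$ is denoted by $U_u$. Such controls can be concatenated when their end values match. They can also be {\it reversed}: since the potential is real, if $u$ steers $f$ to $g$, then $u(T-\cdot)$ steers $\bar g$ to $\bar f$.

A {\it weight} is a positive sequence $\gamma=(\gamma_n)_{n\ge0}$ such that $\gamma_0=1$ and $(n+1)\gamma_{n+1}/\gamma_n$ is nonincreasing. Every weight satisfies
\be\label{leibniz}
\binom nm\gamma_n\le\gamma_m\gamma_{n-m}\quad\mbox{for }0\le m\le n.
\ee
We set $\|f\|_{\gamma,A}=\sum_{n\ge0}\gamma_n\|H_A^nf\|$. For the weight $R^n/(n!)^s$, where $R>0$, we write
$$
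\|f\|_{R,A}=\sum_{n\ge0}\frac{R^n}{(n!)^s}\|H_A^nf\|,\qquad
|v|_R=\sum_{n\ge0}\frac{R^n}{(n!)^s}\|v^{(n)}\|_{L^1(\R)},\qquad
w_R(x)=\sum_{n\ge0}\frac{(Rx)^n}{(n!)^s}.
$$
A compactly supported $v$ is Gevrey of order $s$ if and only if $|v|_R<\infty$ for some $R$. If $\varphi$ runs over an orthonormal basis of eigenfunctions of $H_A$, with eigenvalues $\lambda$, then
\be\label{norm-coef}
\sup_\varphi w_R(\lambda)|\langle f,\varphi\rangle|\le\|f\|_{R,A}\le\sum_\varphi w_R(\lambda)|\langle f,\varphi\rangle| .
\ee

\begin{lemma}\label{lem-w}
For $x,y\ge0$, we have $w_R(x+y)\le w_R(x)w_R(y)$ and $1\le w_R(x)\le e^{2(Rx)^\sigma}$. Moreover,
\be\label{w-loss}
w_{R'}(x)\le4\exp\Big(-\frac{R-R'}{4R}(Rx)^\sigma\Big)w_R(x)\quad\mbox{for }R/2\le R'\le R .
\ee
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{leibniz}. The upper bound on $w_R$ follows from $\sum a_n^s\le(\sum a_n)^s$ with $a_n=(Rx)^{n\sigma}/n!$. For \eqref{w-loss}, let $t_n$ be the terms of the series $w_R(x)$ and let $m=\lfloor\frac12(Rx/2)^\sigma\rfloor$. Then $t_{n+1}\ge2t_n$ for $n<2m$, so $\sum_{n<m}t_n\le t_m\le2^{-m}w_R(x)$. With $\theta=R'/R\ge1/2$, this gives
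$$
w_{R'}(x)\le(2^{-m}+\theta^m)w_R(x)\le4\theta^{m+1}w_R(x).
$$
It remains to use $\theta\le e^{\theta-1}$ and $m+1\ge(Rx)^\sigma/4$.
\end{proof}

By \eqref{norm-coef} and Lemma \ref{lem-w}, $f\in\cG^s$ if and only if $\|f\|_{R,0}<\infty$ for some $R>0$.

\begin{lemma}\label{lem-prop}
Let $\gamma$ be a weight and let $u$ be a control from $A$ to $A'$. Then
$$
\|U_uf\|_{\gamma,A'}\le\exp\Big(2\sum_{n\ge1}\gamma_n\|u^{(n)}\|_{L^1}\Big)\|f\|_{\gamma,A}.
$$
\end{lemma}

\begin{proof}
We may assume that the right-hand side is finite. Then $f$ is smooth, and so is the solution $\psi$ on $\R\times\T$ with $\psi(0)=f$. Differentiating \eqref{sys-W} in time and using the unitarity of the propagator, we get, for $t\ge0$,
$$
\|\partial_t^n\psi(t)\|\le\|\partial_t^n\psi(0)\|+2\int_0^t\sum_{m=1}^n\binom nm|u^{(m)}|\,\|\partial_t^{n-m}\psi\| .
$$
Set $[\psi](t)=\sum_n\gamma_n\|\partial_t^n\psi(t)\|$. By \eqref{leibniz} and Gronwall's lemma, applied to the partial sums,
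\be\label{bracket}
[\psi](t)\le\exp\Big(2\sum_{n\ge1}\gamma_n\|u^{(n)}\|_{L^1}\Big)[\psi](0).
\ee
Since $u$ is constant for $t\le0$ and for $t\ge T$, we have $[\psi](0)=\|f\|_{\gamma,A}$ and $[\psi](T)=\|U_uf\|_{\gamma,A'}$.
\end{proof}

Fix $A$, and let $v$ be supported in $[t_0,t_1]$. Let $U$ be the propagator from $t_0$ to $t_1$ for the control $(A,0)+v$. Set
$$
S(v)=e^{it_1H_A}Ue^{-it_0H_A},\qquad S_1(v)=-i\int_\R e^{itH_A}B(v(t))e^{-itH_A}\,dt .
$$

\begin{lemma}\label{lem-expansion}
There is an absolute constant $C$ such that, if $|v|_R\le1$, then
$$
\|(S(v)-I)f\|_{R,A}\le C|v|_R\|f\|_{R,A},\qquad\|(S(v)-I-S_1(v))f\|_{R,A}\le C|v|_R^2\|f\|_{R,A}.
$$
\end{lemma}

\begin{proof}
We use $[\,\cdot\,]$ for the weight $R^n/(n!)^s$. If $iz_t=H_Az+B(v)g$ and $z=0$ for $t\le t_0$, then Duhamel's formula for each $\partial_t^nz$ and \eqref{leibniz} give $\sup[z]\le2|v|_R\sup[g]$. Let $\psi$ be the controlled solution which equals $\psi^0=e^{-itH_A}f$ for $t\le t_0$. By \eqref{bracket}, $[\psi]\le e^2\|f\|_{R,A}$. The choice $g=\psi$ gives $z=\psi-\psi^0$ and the first estimate. The choice $g=\psi-\psi^0$ gives the second one.
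\end{proof}

\section{Properties of the pendulum operator}\label{sect-pend}

In Sections \ref{sect-pend}--\ref{sect-cascade}, unless stated otherwise, constants depend only on $s$. We assume that $A\ge A_*$, where the constant $A_*$ will be increased finitely many times. We fix $\beta=(1/2+\sigma)/2$, so that $1/2<\beta<\sigma$.

Let $E_A$ be the lowest eigenvalue of $H_A$ and let $\phi_A$ be the corresponding normalized eigenfunction, which is even and positive. We complete $\phi_A$ into an orthonormal basis of real eigenfunctions, each of which is even or odd. The other elements of this basis are called {\it excited states}.

\begin{lemma}\label{lem-basic}
We have $\sqrt A/2\le E_A\le\sqrt A$. The eigenvalue $\lambda$ of an excited state satisfies $\lambda\ge2\sqrt A$, and hence $\lambda-E_A\ge\lambda/2$. Moreover, $\|AWf\|\le3\|H_Af\|$ for $f\in H^2(\T)$.
\end{lemma}

\begin{proof}
By the asymptotics of the Mathieu eigenvalues \cite[(28.8.1)]{NIST}, the two lowest eigenvalues are equivalent to $\sqrt{A/2}$ and $3\sqrt{A/2}$ as $A\to\infty$. This gives the bounds on the eigenvalues. Integration by parts gives
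$$
\|H_Af\|^2=\|f''\|^2+\|AWf\|^2+2A\langle Wf',f'\rangle-A\langle W''f,f\rangle .
$$
Hence $\|AWf\|^2\le\|H_Af\|^2+A\|f\|^2\le5\|H_Af\|^2$.
\end{proof}

\begin{lemma}\label{lem-energy}
Let $f$ be smooth, real, and even or odd. Let $\lambda\in\R$ and $h=(H_A-\lambda)f$. Then
$$
2\|f'\|^2\le f'(0)^2+\lambda f(0)^2+\|h\|\big(2\pi\|f'\|+\|f\|\big).
$$
\end{lemma}

\begin{proof}
The even function $e=(f')^2+(\lambda-AW)f^2$ satisfies $e'=-2hf'-AW'f^2$, and $W'\ge0$ on $[0,\pi]$. Thus $e\le e(0)+2\pi\|h\|\|f'\|$. The mean value of $e$ is $2\|f'\|^2-\langle h,f\rangle$.
\end{proof}

\begin{lemma}\label{lem-gap}
If $\lambda\le\lambda'$ are the eigenvalues of two different excited states of the same parity, then $\lambda'-\lambda\ge c\lambda^{1/6}$.
\end{lemma}

\begin{proof}
Set $K=1+\lambda'-\lambda$ and $M=A+\lambda$. By parity, some real combination $f$ of the two states satisfies $\|f\|=1$ and $f(0)=f'(0)=0$. The function $h=(H_A-\lambda)f$ has norm at most $K$. By Lemma \ref{lem-energy}, $\|f'\|\le CK$, and therefore $\|f\|_{L^\infty}^2\le CK$. Integrating by parts, we obtain
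$$
\|(AW-\lambda)f\|^2=\langle(AW-\lambda)f,h+f''\rangle\le CMK^2 .
$$
For $0<\eps<1/3$, the set $\{|AW-\lambda|\le\eps M\}$ has measure at most $C\sqrt\eps$. Indeed, it is empty if $\lambda\ge4A$; otherwise $\cos x$ is confined there to an interval of length $10\eps$. If $\eps=cK^{-2}$ with $c$ small, this set carries at most half of the mass of $f^2$. Hence $\|(AW-\lambda)f\|^2\ge cM^2K^{-4}$. It follows that $K\ge cM^{1/6}$, which gives the conclusion when $A_*$ is large.
\end{proof}

The next estimate is the basis of the paper. Its proof uses the classical fourth-order equation for a product of two eigenfunctions. For an excited state $\varphi$, set
$$
b_\varphi=\langle W\phi_A,\varphi\rangle\ \mbox{ if $\varphi$ is even},\qquad b_\varphi=\langle\phi_A\sin x,\varphi\rangle\ \mbox{ if $\varphi$ is odd}.
$$

\begin{proposition}\label{pro-coupling}
Every excited state $\varphi$, with eigenvalue $\lambda$, satisfies
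$$
|b_\varphi|\ge\exp\big(-C\sqrt A\,(\lambda/A)^\beta\big).
$$
\end{proposition}

\begin{proof}
Write $\phi=\phi_A$ and $\omega=\lambda-E_A$, and set
$$
F=\phi\varphi,\qquad G=\phi'\varphi-\phi\varphi',\qquad Z=2AW-\lambda-E_A .
$$
The eigenvalue equations give
\be\label{FG}
G'=\omega F,\qquad F''=ZF+2\phi'\varphi',\qquad(2\phi'\varphi')'=ZF'-\omega G .
\ee
Let $F_k=\hat F(k)$. Then $F_0=0$, $F_{-k}=\overline{F_k}$, and $|F_1|=|b_\varphi|$. Set $m=\max_{1\le k\le2\sqrt\lambda}|F_k|$.

\medskip
{\it Step 1: $m\ge c\lambda^{-3}$.} Multiply the second identity of \eqref{FG} by $F$ and integrate. Since $4F\phi'\varphi'=(F')^2-G^2$ and $Z\ge-2\lambda$, we get
\be\label{FG-energy}
3\|F'\|^2\le4\lambda\|F\|^2+\|G\|^2 .
\ee
The first identity gives $|\hat G(k)|\le\lambda|F_k|/|k|$ for $k\ne0$. Integrating the third one gives $|\hat G(0)|\le2A|F_1|/\omega\le\lambda m$. If $|k|>2\sqrt\lambda$, then $4\lambda+\lambda^2/k^2\le2k^2$, so these modes can be absorbed into the left-hand side of \eqref{FG-energy}. Thus $\|F'\|\le C\lambda^{5/4}m$. As $F_0=0$ and $G'=\omega F$, it follows that
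$$
\sqrt\lambda\,|F(0)|+|G(0)|\le C\lambda^3m .
$$
On $[0,\pi]$, the function $\phi''=(AW-E_A)\phi$ is first negative and then positive, and $\phi'$ vanishes at both ends. Hence $\phi(0)=\max\phi\ge1$. By Lemma \ref{lem-energy},
$$
\lambda F(0)^2+G(0)^2=\phi(0)^2\big(\lambda\varphi(0)^2+\varphi'(0)^2\big)\ge2\|\varphi'\|^2\ge c .
$$
The last inequality holds because $\varphi$, being orthogonal to $\phi>0$, has a zero. This proves Step 1.

\medskip
{\it Step 2: a bound for $m$ in terms of $F_1$.} By \eqref{FG}, $F''''=(ZF)''+(ZF')'-\omega^2F$. With $D_k=(2k-1)(F_k-F_{k-1})$, the $k$-th Fourier coefficient of this equation reads
$$
Ak\,(D_{k+1}-D_k)=\big(k^4-2(\lambda+E_A)k^2+\omega^2\big)F_k .
$$
Set $\nu=6\lambda/\sqrt A\ge1$. For $1\le k\le2\sqrt\lambda$, we deduce that
$$
|D_{k+1}|\le|D_k|+\frac{\nu^2}k|F_k|,\qquad|F_{k+1}|\le|F_k|+\frac1k|D_{k+1}| .
$$
Therefore $Y_k=\max(|F_k|,|D_k|/\nu)$ satisfies $Y_1=|F_1|$ and $Y_{k+1}\le(1+\nu/k)^2Y_k$. Since $0<2\beta-1<1$, we have $\log(1+x)\le Cx^{2\beta-1}$ for $x\ge0$. Consequently,
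$$
m\le|F_1|\exp\Big(C\sum_{1\le k\le2\sqrt\lambda}(\nu/k)^{2\beta-1}\Big)\le|F_1|\exp\big(C\nu^{2\beta-1}\lambda^{1-\beta}\big).
$$
The quantity $\nu^{2\beta-1}\lambda^{1-\beta}$ equals $6^{2\beta-1}\sqrt A(\lambda/A)^\beta$, and it is at least $c\log\lambda$. The conclusion follows from Step 1.
\end{proof}

\section{Local exact controllability in a strong field}\label{sect-local}

Let $q$ be the exponent given by Lemma \ref{lem-moment} in the appendix, and set $p=\beta\sigma/(\sigma-\beta)$. Then $p(1-s/2)=\beta(\sigma-1/2)/(\sigma-\beta)>1/2$. We can thus fix $\delta\in(0,1/4]$ such that
\be\label{delta}
q\delta\le1/8\qquad\mbox{and}\qquad p\,(1-s/2-2\delta)\ge1/2 .
\ee
Set
$$
\tau_A=A^{-\delta},\qquad R_A=A^{s/2-1},\qquad\Lambda(A,R)=A^{1/8}+(R\sqrt A)^\sigma+\sqrt A\,(R_A/R)^p .
$$
The radius $R_A$ is chosen so that $(R_AA)^\sigma=\sqrt A$. By \eqref{delta}, $R_A\le\tau_A^2/2$ when $A_*$ is large.

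\subsection{Control to the ground state}

\begin{proposition}\label{pro-local}
There is a constant $C_1$ with the following property. Let $R_A\le R\le1$, and let $\psi=z\phi_A+r$, where $z\in\mC$,
$$
|z|\ge1/2,\qquad\mbox{and}\qquad\|r\|_{R,A}\le e^{-C_1\Lambda(A,R)} .
$$
Then there is $v$ supported in $[0,\tau_A]$, with $|v|_{R/2}\le1$, such that the control $(A,0)+v$ steers $\psi$ to a multiple of $\phi_A$.
\end{proposition}

\begin{proof}
Write $\Lambda=\Lambda(A,R)$ and $\phi=\phi_A$, and let $P^\perp$ be the orthogonal projection onto $\phi^\perp$. For $n\ge1$, set
$$
\varrho_n=\frac R2\Big(1+\frac1n\Big),\qquad I_n=\Big[\tau_A\Big(1-\frac1n\Big),\tau_A\Big(1-\frac1{n+1}\Big)\Big].
$$
We construct $r_n\in\phi^\perp$, and $v_n$ supported in $I_n$, such that $S(v_n)(\phi+r_n)$ is a multiple of $\phi+r_{n+1}$. We start with $\phi+r_1=\psi/\langle\psi,\phi\rangle$. Put $\eps_n=\|r_n\|_{\varrho_n,A}$, so that $\eps_1\le4e^{-C_1\Lambda}$.

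Given $r_n$, we choose $v_n=(v_{n,1},v_{n,2})$ such that $P^\perp S_1(v_n)\phi=-r_n$. By parity, this means that every excited state $\varphi$ satisfies
$$
ib_\varphi\int v_{n,j}(t)e^{i(\lambda-E_A)t}\,dt=\langle r_n,\varphi\rangle ,
$$
where $j=1$ if $\varphi$ is even and $j=2$ if $\varphi$ is odd. By Lemmas \ref{lem-basic} and \ref{lem-gap}, Lemma \ref{lem-moment} applies to each of these two moment problems, with constants independent of $A$. Using \eqref{norm-coef}, \eqref{w-loss}, \eqref{delta}, and Proposition \ref{pro-coupling}, we obtain
$$
|v_n|_{\varrho_{n+1}}\le\eps_n\exp\big(Cn^{2q}A^{1/8}\big)\sum_\varphi\exp\Big(C\sqrt A(\lambda/A)^\beta-2cn^{-2}(R\lambda)^\sigma\Big).
$$
We have $(R\lambda)^\sigma=\sqrt A\,(R/R_A)^\sigma(\lambda/A)^\sigma$. Maximizing over $\lambda/A$ gives
$$
C\sqrt A(\lambda/A)^\beta-cn^{-2}(R\lambda)^\sigma\le C'n^{2p/\sigma}\sqrt A\,(R_A/R)^p .
$$
Since $H_A\ge H_0$, the min-max principle gives
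$$
\sum_\varphi e^{-cn^{-2}(R\lambda)^\sigma}\le\sum_{k\in\Z}e^{-cn^{-2}(Rk^2)^\sigma}\le Cn^2A .
$$
Thus, for some constant $q'$,
\be\label{vn}
|v_n|_{\varrho_{n+1}}\le e^{Cn^{q'}\Lambda}\eps_n .
\ee

Suppose that
\be\label{small}
\eps_n\le1\qquad\mbox{and}\qquad|v_n|_{\varrho_{n+1}}\le2^{-n-2} .
\ee
Then $z_n=\langle S(v_n)(\phi+r_n),\phi\rangle$ satisfies $|z_n-1|\le4\|v_n\|_{L^1}\le1/2$, and
$$
r_{n+1}=z_n^{-1}P^\perp\Big[\big(S(v_n)-I-S_1(v_n)\big)\phi+\big(S(v_n)-I\big)r_n\Big].
$$
Note that $\|\phi\|_{R,A}=w_R(E_A)\le e^{2\Lambda}$. By Lemma \ref{lem-expansion} and \eqref{vn},
$$
\eps_{n+1}\le e^{Cn^{q'}\Lambda}\eps_n^2 .
$$
Since $\sum2^{-n}n^{q'}<\infty$, it follows that $\eps_n\le(e^{C\Lambda}\eps_1)^{2^{n-1}}$, provided that \eqref{small} holds at all earlier steps. If $C_1$ is large, this bound and \eqref{vn} imply \eqref{small} at step $n$. So the construction never stops, and $\eps_n\to0$.

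Set $v=\sum v_n$. Then $|v|_{R/2}\le1$, and $S(v)\psi$ is the limit of $S(v_n)\cdots S(v_1)\psi$. The latter state is a multiple of $\phi+r_{n+1}$ and has norm $\|\psi\|$. Hence $P^\perp S(v)\psi=0$.
\end{proof}

\subsection{Exact deepening of the well}
Define $\kappa>1$ by $\kappa^{1-s/2}=2$, so that $R_{\kappa A}=R_A/2$. Fix a function $a:\R\to[1/\kappa,1]$, Gevrey of order $s$, which equals $1/\kappa$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. In this subsection, $A\ge\kappa A_*$.

\begin{lemma}\label{lem-adiabatic}
Let $\tau>0$, and let $\psi$ solve \eqref{sys-W} with $u(t)=(Aa(t/\tau),0)$ and $\psi(0)=\phi_{A/\kappa}$. Then
$$
\|(H_A-E_A)^n\psi(\tau)\|\le(C/\tau)^n(n!)^s\quad\mbox{for }n\ge1 .
$$
\end{lemma}

\begin{proof}
{\it Step 1: a frame in which the ground state is fixed.} By Lemma \ref{lem-basic}, the norms $\|H_{bA}f\|$, $b\in[1/\kappa,1]$, are uniformly equivalent, and they dominate $c\sqrt A\|f\|$. Let $b_0\in[1/\kappa,1]$. On the circle $|\zeta-E_{b_0A}|=\frac12\sqrt{b_0A}$, the same lemma gives
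$$
\|H_A(H_{b_0A}-\zeta)^{-1}\|+\|AW(H_{b_0A}-\zeta)^{-1}\|\le C .
$$
We expand $(H_{bA}-\zeta)^{-1}$ in a Neumann series and integrate over this circle. It follows that $E_{bA}$ and $\phi_{bA}$ extend holomorphically to a disc $|b-b_0|<c$, where
$$
|E_{bA}|\le C\sqrt A,\qquad\|H_A(\phi_{bA}-\phi_{b_0A})\|\le C|b-b_0|\sqrt A .
$$
Set $e_b=\phi_{bA}+\phi_A$ and
$$
J(b)f=f-2\,\frac{\int_\T fe_b}{\int_\T e_b^2}\,e_b,\qquad L(b)=\tau J(b)(H_{bA}-E_{bA})J(b).
$$
For real $b$, we have $\int_\T e_b^2\ge2$, because ground states are positive. After decreasing $c$, the operator $J(b)$ is therefore holomorphic on the discs, and uniformly bounded for both norms $\|f\|$ and $\|H_Af\|$. It is an involution which exchanges $\phi_A$ and $-\phi_{bA}$, and it is unitary for real $b$.

Let $f^\perp$ be the component of $f$ orthogonal to $\phi_A$. Since $L(b)\phi_A=0$, we have $\|L(b)f\|\le C\tau\|H_Af^\perp\|$ on the discs. For real $b$, the function $J(b)f^\perp$ is orthogonal to $\phi_{bA}$. Lemma \ref{lem-basic} then gives $\|L(b)f\|\ge c\tau\|H_Af^\perp\|$.

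The function $\chi(y)=\exp\big(i\tau\int_0^yE_{a(y')A}\,dy'\big)J(a(y))\psi(\tau y)$ is constant for $y\le0$. It satisfies
$$
i\chi'=G(y)\chi,\qquad G=L(a)+ia'J'(a)J(a),
$$
and $G(y)$ is self-adjoint. Set $\|f\|_*=\tau\|H_Af^\perp\|+\|f\|$. The composition of a bounded holomorphic function with $a$ is Gevrey of order $s$, with constants that depend only on the bound, the radius of the discs, and $a$. Hence there is $M\ge1$, independent of $A$ and $\tau$, such that
\be\label{G-bounds}
\|G^{(m)}(y)f\|\le M^{m+1}(m!)^s\|f\|_*\quad(m\ge0),\qquad\|f\|_*\le M\big(\|G(y)f\|+\|f\|\big).
\ee

\medskip
{\it Step 2: the derivatives of $\chi$.} On $[0,1]$, set
$$
x_n=\|\chi^{(n)}\|,\qquad X_n=\|\chi^{(n)}\|_*,\qquad\Sigma_n=\sum_{m=1}^n\binom nmM^{m+1}(m!)^sX_{n-m}.
$$
Differentiating the equation $n$ times and using \eqref{G-bounds}, we get
\be\label{xX}
x_n(y)\le\int_0^y\Sigma_n\quad(n\ge1),\qquad X_n\le M(x_{n+1}+x_n+\Sigma_n)\quad(n\ge0).
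\ee
Since $x_0=1$, Gronwall's lemma gives $X_0\le C_0:=Me^{M^3}$. We claim that, for $K$ large depending only on $M$,
$$
X_n(y)\le Y_n(y):=C_0K^n\big((n+1)!\big)^se^{K(n+1)y}.
$$
Let $n\ge1$ and assume this for all smaller indices. For $1\le m\le N$, we have $\binom Nm\ge N-m+1$, and thus
$$
\binom Nm(m!)^s\big((N-m+1)!\big)^s=(N!)^s\binom Nm^{1-s}(N-m+1)^s\le N(N!)^s .
$$
We apply this with $N=n$ and $N=n+1$. If $K\ge2M$ and $\eta=2M^3/K$, it gives
$$
\Sigma_n\le\eta Y_n,\qquad x_n\le\eta Y_n,\qquad\Sigma_{n+1}\le(n+1)(M^2X_n+\eta Y_n).
$$
Moreover, $(n+1)\int_0^yY_n\le Y_n(y)/K$. By \eqref{xX}, the finite number $\Theta=\max_{[0,1]}X_n/Y_n$ satisfies
$$
\Theta\le2M\eta+M(M^2\Theta+\eta)/K .
$$
Hence $\Theta\le1$ for large $K$, and the claim is proved. Finally, $G=L(1)$ for $y\ge1$, so that $\tau^n\|(H_A-E_A)^n\psi(\tau)\|=x_n(1)\le Y_n(1)\le C^n(n!)^s$.
\end{proof}

\begin{proposition}\label{pro-ramp}
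There is $v$ supported in $[\tau_A,2\tau_A]$, with $|v|_{R_A}\le1$, such that the control $(Aa(t/\tau_A),0)+v(t)$ steers $\phi_{A/\kappa}$ to a multiple of $\phi_A$ in time $2\tau_A$.
\end{proposition}

\begin{proof}
Take $\tau=\tau_A$ in Lemma \ref{lem-adiabatic}, and write $\psi(\tau)=z\phi_A+r$ with $r$ orthogonal to $\phi_A$. By Lemma \ref{lem-basic}, $\|H_A^nr\|\le(C/\tau)^n(n!)^s$ for $n\ge0$. Hence, for $n\ge0$ and $m\ge1$,
$$
\|H_A^nr\|\le A^{-m/2}\|H_A^{n+m}r\|\le\Big(\frac{Cm^s}{\tau\sqrt A}\Big)^m\Big(\frac C\tau\Big)^n(n!)^s .
$$
Choose $m=\lfloor c(\tau\sqrt A)^\sigma\rfloor$ with $c$ small. For large $A$, this yields
$$
\|r\|_{\tau^2,A}\le C\exp\big(-c(\tau\sqrt A)^\sigma\big),
$$
and in particular $|z|\ge1/2$. By \eqref{delta} and the inequality $\sigma(1/2-\delta)>1/8$,
$$
\Lambda(A,\tau^2)\le A^{1/8}+\tau^\sigma(\tau\sqrt A)^\sigma+1=o\big((\tau\sqrt A)^\sigma\big)\quad\mbox{as }A\to\infty .
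$$
So Proposition \ref{pro-local} applies with $R=\tau^2$ when $A_*$ is large. Since $R_A\le\tau^2/2$, the conclusion follows.
\end{proof}

\section{Local exact controllability for an exponential weight}\label{sect-cascade}

In the next proposition, the state has to be regular, but it has to be small only for the weight $e^{\rho\sqrt\lambda}$.

\begin{proposition}\label{pro-cascade}
There are constants $\rho$ and $C$ with the following property. Let $A_0\ge A_*$, and let $\Pi_E$ be the spectral projection of $H_{A_0}$ on $[0,E]$. Assume that $\|\psi\|_{R,A_0}<\infty$ for some $R>0$, and that
\be\label{basin}
\|\psi-\phi_{A_0}\|\le e^{-\rho\sqrt{A_0}},\qquad\|\psi-\Pi_E\psi\|\le e^{-\rho\sqrt E}\quad\mbox{for }E\ge A_0 .
\ee
Then some control from $A_0$ to $A_0$, of duration at most $CA_0^{-\delta}$, steers $\psi$ to a multiple of $\phi_{A_0}$.
\end{proposition}

\begin{proof}
Set $A_j=\kappa^jA_0$, $\tau_j=\tau_{A_j}$, $R_j=R_{A_j}$, and $\psi_j=\Pi_{A_j}\psi$. Then
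\be\label{scales}
R_{j+1}=R_j/2,\qquad\Lambda(A_j,R_j)\le3\sqrt{A_j},\qquad w_{R_j}(A_j)\le e^{2\sqrt{A_j}} .
\ee
Also, $\|\psi_j\|\ge1/2$ if $\rho\ge1$. We construct controls $u^j=(\alpha^j,0)+v^j$ from $A_0$ to $A_j$, of duration at most $3\sum_{i\le j}\tau_i$, such that:
\begin{itemize}
\item[$i)$] $\alpha^j$ consists of constant pieces and of one translate of each ramp $A_ia(t/\tau_i)$, $1\le i\le j$;
\item[$ii)$] $|v^j|_{R_{j+1}}\le2j+1$;
\item[$iii)$] $u^j$ steers $\psi_j$ to a multiple of $\phi_{A_j}$.
\end{itemize}
By \eqref{basin} and \eqref{scales}, $\|\psi_0-\phi_{A_0}\|_{R_0,A_0}\le e^{(2-\rho)\sqrt{A_0}}$. If $\rho\ge3C_1+2$, Proposition \ref{pro-local} provides $u^0$.

Let $j\ge1$ and assume that $u^{j-1}$ is constructed. Let $u=(\alpha,0)+v$ be the control $u^{j-1}$ followed by the control of Proposition \ref{pro-ramp} from $A_{j-1}$ to $A_j$. Then $|v|_{R_j}\le2j$, and $U_u\psi_{j-1}=z\phi_{A_j}$ with $|z|\ge1/2$.

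\medskip
{\it Step 1: propagation along $u$.} We claim that, for a constant $C_2$ independent of $j$, $A_0$, and $\rho$,
\be\label{history}
\|U_uf\|_{R_j,A_j}\le e^{C_2\sqrt{A_j}}\|f\|_{R_j,A_0}\quad\mbox{for all }f .
\ee
Let $N=\sqrt{A_j}$ and consider the weight
$$
\gamma_n=\prod_{m=1}^n\frac{R_j}{m\max(m,N)^{s-1}} .
$$
It satisfies $\gamma_1=1/N$. Since $N^m/m!\le e^N$, we have, for $n\ge1$,
\be\label{gamma}
e^{-N}\frac{R_j^n}{(n!)^s}\le\gamma_n\le\frac{R_j^n}{(n!)^s},\qquad\gamma_n\le\frac1N\,\frac{R_j^{n-1}}{(n!)^s}.
\ee
The $n$-th derivative of the $i$-th ramp has $L^1$-norm at most $A_iC^n(n!)^s\tau_i^{1-n}$. Moreover, $R_j/\tau_i\le\tau_j$ for $i\le j$. Hence, when $A_*$ is large,
$$
\sum_{n\ge1}\gamma_n\|u^{(n)}\|_{L^1}\le2j+\frac CN\sum_{i=1}^jA_i\sum_{n\ge1}(C\tau_j)^{n-1}\le C'N .
$$
Lemma \ref{lem-prop} and \eqref{gamma} now give \eqref{history}.

\medskip
{\it Step 2: removal of the $j$-th band.} Let $f$ be any function such that
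\be\label{band}
\|f\|_{R_j,A_0}\le e^{-(C_2+3C_1)\sqrt{A_j}} .
\ee
By \eqref{history} and \eqref{scales}, Proposition \ref{pro-local} applies to $U_u(\psi_{j-1}+f)=z\phi_{A_j}+U_uf$, with $A=A_j$ and $R=R_j$. We append the resulting control to $u$. This gives a control which satisfies $i)$ and $ii)$, and which steers $\psi_{j-1}+f$ to a multiple of $\phi_{A_j}$.

For $f=\psi_j-\psi_{j-1}$, it follows from \eqref{basin} and \eqref{scales} that
$$
\|f\|_{R_j,A_0}\le w_{R_j}(A_j)\|f\|\le e^{(2-\rho/\sqrt\kappa)\sqrt{A_j}} .
$$
We fix $\rho=\sqrt\kappa\,(C_2+3C_1+2)$. Then \eqref{band} holds, and $u^j$ is constructed.

\medskip
{\it Step 3: the last band.} If $R_j\le R/2$, then \eqref{norm-coef} and \eqref{w-loss} give
$$
\|\psi-\psi_{j-1}\|_{R_j,A_0}\le4\|\psi\|_{R,A_0}\sum_{\lambda>A_{j-1}}e^{-(R\lambda)^\sigma/8}=O\big(e^{-(RA_{j-1})^\sigma/16}\big)\quad\mbox{as }j\to\infty .
$$
Here the sum is over the eigenvalues of $H_{A_0}$, and the implied constant depends on $\psi$ and $R$. Since $\sigma>1/2$, the function $f=\psi-\psi_{j-1}$ satisfies \eqref{band} for some $j$. With this choice of $f$, Step 2 steers $\psi$ itself to a multiple of $\phi_{A_j}$.

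The ground states are real. The reversed controls of Proposition \ref{pro-ramp} therefore bring this state back to a multiple of $\phi_{A_0}$. The whole control is a finite concatenation, and its duration is at most $5\sum_{i\ge0}\tau_i\le CA_0^{-\delta}$.
\end{proof}

\section{Approximate controllability for exponential weights}\label{sect-approx}

Let $\cO$ be the space of functions $f$ such that
$$
N_\rho(f):=\sum_{k\in\Z}e^{\rho|k|}|\hat f(k)|<\infty\quad\mbox{for every }\rho>0 .
$$
These are the periodic entire functions, and $\cG^s\subset\cO$ because $s<2$. Each $N_\rho$ is a Banach algebra norm, for which $e^{it\Delta}$, with $\Delta=\partial_x^2$, is a strongly continuous group of isometries. Hence, for $u\in L^1(0,T)$, the propagator $U_u$ of \eqref{sys-W} is bounded for $N_\rho$ and depends continuously on $u$.

For $f,g\in\cO$ and $T\ge0$, we write $f\to_Tg$ if the following holds: for all $\rho,\eps>0$, there are $T'<T+\eps$, $u\in L^1(0,T')$, and $\theta\in\R$ such that $N_\rho(e^{i\theta}U_uf-g)<\eps$. By density, one can then take $u\in\cU^s_{T'}$. This relation is closed with respect to $g$. Moreover, $f\to_Tg$ and $g\to_{T'}h$ imply $f\to_{T+T'}h$.

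\begin{lemma}\label{lem-saturation}
Let $V\in C([0,T];\cO)$ be real, and let $\psi$ solve
\be\label{sys-V}
i\psi_t=-\psi_{xx}+V\psi
\ee
with $\psi(0)\in\cO$. Then $\psi(0)\to_T\psi(T)$.
\end{lemma}

\begin{proof}
We first prove, by induction on $n\ge1$, that
\be\label{phases}
f\to_0e^{i\varphi}f\quad\mbox{for all $f\in\cO$ and all real trigonometric polynomials $\varphi$ of degree $\le n$.}
\ee
For $v\in\R^2$, the constant control $v/h$ on $(0,h)$ yields $e^{ih\Delta-iB(v)}f$. By Duhamel's formula, this tends to $e^{-iB(v)}f$ in $\cO$ as $h\to0$. This proves \eqref{phases} for $n=1$.

Assume \eqref{phases} for some $n$, and let $\varphi$ have degree at most $n$. For $0\le y\le1$, set $z(y)=e^{-i\varphi/h}e^{ih^2y\Delta}e^{i\varphi/h}f$. Then $f\to_{h^2}z(1)$, $z\in C^1([0,1];\cO)$, and
$$
z_y+i(\varphi')^2z=ih^2z_{xx}-h(2\varphi'z_x+\varphi''z).
$$
Fix $\rho$ and set $r=\rho+2-y$. The term $ih^2z_{xx}$ does not change the moduli of the Fourier coefficients. Hence, for $h\le1$ and almost every $y$,
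$$
\frac d{dy}N_r(z)\le(-1+Ch)N_r(z_x)+CN_r(z),
$$
where $C$ depends only on $\rho$ and $\varphi$. So $N_{\rho+1}(z)$ stays bounded as $h\to0$. It follows that $N_\rho(z_y+i(\varphi')^2z)=O(h)$, and that $z(1)$ tends to $e^{-i(\varphi')^2}f$ in $\cO$. Thus $f\to_0e^{-i(\varphi')^2}f$.

Given $\zeta\in\mC$, choose real $\varphi_1,\varphi_2$ of degree at most $n$ with $\varphi_1'+i\varphi_2'=e^{inx}+\bar\zeta e^{-ix}$. Then
$$
(\varphi_1')^2+(\varphi_2')^2=1+|\zeta|^2+2\Re\big(\zeta e^{i(n+1)x}\big).
$$
This proves \eqref{phases} for $n+1$.

By density, $f\to_0e^{i\varphi}f$ for every real $\varphi\in\cO$. Also, $f\to_te^{it\Delta}f$. If $V$ does not depend on time, the conclusion follows from Trotter's product formula in each norm $N_\rho$. The general case follows by approximating $V$ by step functions of time.
\end{proof}

The next lemma produces an entire potential, although it assumes smallness only in $L^2$.

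\begin{lemma}\label{lem-L2}
For $0<T\le1$, there is $\eps>0$ with the following property. If $f\in\cG^s$ and $\|f-1\|<\eps$, then some real $V\in C([0,T];\cO)$ steers \eqref{sys-V} from $f$ to a constant at time $T$.
\end{lemma}

\begin{proof}
Fix $\chi\ge0$, Gevrey of order $s$ and supported in $[0,T]$, with $\int\chi=1$. In this proof, the constants depend on $\chi$, but not on $R$, provided that $R$ is small. For $g$ with mean zero and $\|g\|_{R,0}<\infty$, set
$$
V=2\chi(t)\,\Re\big(ie^{it\Delta}g\big)\in C([0,T];\cO).
$$
With $\gamma_n=R^n/(n!)^s$, inequality \eqref{leibniz} gives $\sum\gamma_n\|\partial_t^nV\|_{L^2((0,T)\times\T)}\le C\|g\|_{R,0}$.

We use the Strichartz estimate on $(0,T)\times\T$:
$$
\|z\|_Y:=\|z\|_{L^\infty_tL^2_x}+\|z\|_{L^4_{t,x}}\le C\big(\|z(0)\|+\|iz_t+z_{xx}\|_{L^{4/3}_{t,x}}\big).
$$
It follows from Zygmund's $L^4$ inequality \cite{Zy74}, duality, and the Christ--Kiselev lemma \cite{CK01}. Let $\psi^0=e^{it\Delta}f$. For $j\ge0$, let $\psi^{j+1}$ solve $(i\partial_t+\Delta)\psi^{j+1}=V\psi^j$ and vanish for $t\le0$. We apply the estimate to each time derivative and use H\"older's inequality and \eqref{leibniz}. This gives
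$$
\|\psi^j(T)\|_{R,0}\le\sum_n\gamma_n\|\partial_t^n\psi^j\|_Y\le C^{j+1}\|g\|_{R,0}^j\|f\|_{R,0} .
$$
The same bound holds for the associated multilinear maps. For small $g$, the series $\psi=\sum\psi^j$ is the solution of \eqref{sys-V} with initial state $f$. The projection of $e^{-iT\Delta}\psi(T)$ on the functions with mean zero can thus be written as
\be\label{endpoint}
f-\hat f(0)+\mathcal Lg+\mathcal N(g).
\ee
Here $\mathcal Lg$ is the term $j=1$ for the initial state $1$, and $\mathcal N(0)=0$. If $r$ is small and $\|f-1\|_{R,0}\le r$, then $\mathcal N$ is $Cr$-Lipschitz on the ball $\|g\|_{R,0}\le r$. Explicitly,
$$
\widehat{\mathcal Lg}(k)=\hat g(k)-m_k\overline{\hat g(-k)},\qquad m_k=\int\chi(t)e^{2ik^2t}\,dt,\qquad k\ne0 .
$$
We have $|m_k|<1$ and $m_k\to0$. So the real-linear map $\mathcal L$ has an inverse which is bounded for $\|\cdot\|_{R,0}$, uniformly in $R$. By the contraction principle, there is $\eps>0$, {\it independent of $R$}, such that \eqref{endpoint} vanishes for some $g$ whenever $\|f-1\|_{R,0}<\eps$. Finally, if $f\in\cG^s$, then $\|f-1\|_{R,0}$ tends to $\|f-1\|$ as $R\to0$. It suffices to take $R$ small.
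\end{proof}

\begin{proposition}\label{pro-approx}
If $f,g\in\cG^s$ and $\|f\|=\|g\|=1$, then $f\to_0g$.
\end{proposition}

\begin{proof}
We use the following theorem of Beauchard and Pozzoli \cite{BP}. For all unit vectors $f_0,f_1\in L^2(\T)$ and all $\eta>0$, some piecewise constant control steers \eqref{sys}, in time at most $\eta$, from $f_0$ to a state at $L^2$-distance less than $\eta$ from $e^{i\theta}f_1$, for some $\theta\in\R$.

Let $0<T\le1$. By this theorem and density, there are $T'\le T$, $u\in\cU^s_{T'}$, and $\theta\in\R$ such that $\|e^{i\theta}U_uf-1\|<\eps$, where $\eps$ is given by Lemma \ref{lem-L2}. By Lemma \ref{lem-prop} with a small radius $R$, we have $U_uf\in\cG^s$. Hence a real potential which is continuous in time with values in $\cO$ steers $f$ exactly to a constant in time at most $2T$. We apply the same argument to $\bar g$ and reverse time. Lemma \ref{lem-saturation} then gives $f\to_{2T}1$ and $1\to_{2T}g$. Since $T$ is arbitrary, the conclusion follows.
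\end{proof}

\section{Small-time exact controllability - Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sect-proof}

\subsection{Proof of Theorem \ref{thm1}}
The $L^2$-norm is conserved. By Lemma \ref{lem-prop} with a small radius $R$, the controls of $\cU^s_T$ preserve $\cG^s$. This gives one inclusion.

For the other one, let $\eta>0$. Take $\rho$ and $C$ from Proposition \ref{pro-cascade}, and choose $A_0\ge A_*$ such that $CA_0^{-\delta}\le\eta$ and $4\pi/A_0\le\eta$. Fix a control $u^*$ from $0$ to $A_0$ of duration $\eta$, and set $g=U_{u^*}^{-1}\phi_{A_0}$. Lemma \ref{lem-prop}, applied to the reversed control, shows that $g\in\cG^s$.

Consider the weight $\gamma_n=\rho^{2n}/(2n)!$, for which $\sum\gamma_n\lambda^n=\cosh(\rho\sqrt\lambda)$. Since $s<2$, the series $\sum_{n\ge1}\gamma_n\|(u^*)^{(n)}\|_{L^1}$ converges. By Lemma \ref{lem-prop}, there is $K$ such that
$$
\|U_{u^*}f-\phi_{A_0}\|_{\gamma,A_0}\le K\|f-g\|_{\gamma,0}\le KN_\rho(f-g)\quad\mbox{for }f\in\cO .
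$$
For every $h$, the norm $\|h\|_{\gamma,A_0}$ dominates both $\|h\|$ and $\cosh(\rho\sqrt E)\|h-\Pi_Eh\|$. Therefore $U_{u^*}f$ satisfies \eqref{basin} as soon as $N_\rho(f-g)$ is small enough. If moreover $f\in\cG^s$, then $\|U_{u^*}f\|_{R,A_0}<\infty$ for some $R>0$, again by Lemma \ref{lem-prop}.

By Proposition \ref{pro-approx}, a control from $0$ to $0$ of duration at most $\eta$ steers $\psi_0$ to such an $f\in\cG^s$, up to a phase. We continue with $u^*$ and then with the control of Proposition \ref{pro-cascade}. Thus a control from $0$ to $A_0$ of duration at most $3\eta$ steers $\psi_0$ to a multiple of $\phi_{A_0}$. Let $\psi_1\in\cG^s$ have norm one. Applying the same argument to $\bar\psi_1$ and reversing time, we steer $\phi_{A_0}$ to a multiple of $\psi_1$ by a control from $A_0$ to $0$ of duration at most $3\eta$.

We now return to \eqref{sys}, whose solutions differ from those of \eqref{sys-W} only by phases. Under the constant control $(-A_0,0)$, the function $e^{i(A_0-E_{A_0})t}\phi_{A_0}$ solves \eqref{sys}, and $A_0-E_{A_0}\ge A_0/2$. Waiting for a time at most $\eta$ between the two parts therefore produces any prescribed phase. So $\psi_0$ is steered exactly to $\psi_1$ by a control in $\cU^s_{T'}$ with $T'\le7\eta$.

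To arrive at the prescribed time $T$, take $\eta=T/14$. Steer $\psi_0$ to the constant $1$, stay there with $u=0$ as long as needed, and then steer $1$ to $\psi_1$. \qed

\subsection{Proof of Theorem \ref{thm2}}
Let $\Gamma$ be the group generated by $\cI$. The closed span of the functions $e^{im\cdot x}$, $m\in k+\Gamma$, is invariant under \eqref{sys-d}. Hence the condition is necessary.

For sufficiency, it is enough to treat the case $l=k+nb$, with $b\in\cI$ and $n\in\Z$, and to concatenate. Let $f$ solve \eqref{sys} with the potential $V(t,y)=u_1(t)\cos y+u_2(t)\sin y$. Then
$$
\psi(t,x)=e^{ik\cdot x-i|k|^2t}f\big(|b|^2t,\ b\cdot x-2(k\cdot b)t\big)
$$
solves the Schr\"odinger equation on $\T^d$ with the potential $|b|^2V\big(|b|^2t,\,b\cdot x-2(k\cdot b)t\big)$. If $u\in\cU^s_{|b|^2T}$, this potential is a combination of $\cos(b\cdot x)$ and $\sin(b\cdot x)$ whose coefficients form an element of $\cU^s_T$. By Theorem \ref{thm1}, we can choose $u$ such that $f(0,y)=1$ and $f(|b|^2T,y)=e^{i|k|^2T}e^{iny}$. Then $\psi(0,x)=e^{ik\cdot x}$ and $\psi(T,x)=e^{il\cdot x}$. \qed

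\appendix

\section{A moment problem in Gevrey classes}\label{sect-app}

\begin{lemma}\label{lem-moment}
Let $c_0>0$, and let $\Omega\subset[1,\infty)$ be such that $\omega'-\omega\ge c_0\omega^{1/6}$ for all $\omega<\omega'$ in $\Omega$. Let $I$ be a closed interval of length $\tau\in(0,1]$, let $0<R\le1$, and let $d_\omega\in\mC$ satisfy $\sum w_R(\omega)|d_\omega|<\infty$. Then there is a real function $v$ supported in $I$ such that
$$
\int v(t)e^{i\omega t}\,dt=d_\omega\ \mbox{ for }\omega\in\Omega,\qquad|v|_R\le e^{C\tau^{-q}}\sum_{\omega\in\Omega}w_R(\omega)|d_\omega| .
$$
Here $q$ depends only on $s$, and $C$ depends only on $s$ and $c_0$.
\end{lemma}

\begin{proof}
A translation changes only the arguments of the $d_\omega$, so we take $I=[-\tau/2,\tau/2]$. Let $\Omega^*=\Omega\cup(-\Omega)$. For $\omega\in\Omega$, let $n(r)$ be the number of points of $\Omega^*\setminus\{\omega\}$ at distance at most $r$ from $\omega$. The set $\Omega^*$ is uniformly separated. For $r\ge1$, it has at most $Cr^{5/6}$ points in $[-r,r]$, and its points outside this interval are $cr^{1/6}$-separated. Hence $n(r)\le Cr^{5/6}$ for all $r>0$. The entire function
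$$
P_\omega(z)=\prod_{\omega'\in\Omega^*\setminus\{\omega\}}\Big(1-\frac z{\omega'-\omega}\Big)
$$
therefore satisfies
$$
\log|P_\omega(z)|\le\int_0^\infty\frac{|z|\,n(r)}{r(r+|z|)}\,dr\le C|z|^{5/6}.
$$

Set $\sigma_1=\max(\sigma,5/6)$ and $\sigma_2=(1+\sigma_1)/2$. Let $\chi$ be a Gevrey function of order $1/\sigma_2$, supported in $[-1/4,1/4]$, with integral one. Set $h(z)=\int\chi(t)e^{izt}\,dt$. Then $h(0)=1$, and $|h(x)|\le Ce^{-c|x|^{\sigma_2}}$ on $\R$. The function
$$
F_\omega(z)=P_\omega(z-\omega)\,h\big(\tau(z-\omega)\big)
$$
equals $1$ at $\omega$ and vanishes at the other points of $\Omega^*$. It has exponential type at most $\tau/2$ and decays rapidly on $\R$. By the Paley--Wiener theorem, $F_\omega(z)=\int g_\omega(t)e^{izt}\,dt$ for a smooth $g_\omega$ supported in $I$. Fourier inversion and Lemma \ref{lem-w} give
$$
|g_\omega|_R\le\frac\tau{2\pi}\int_\R w_R(|x|)|F_\omega(x)|\,dx\le Cw_R(\omega)\int_\R e^{C|y|^{\sigma_1}-c|\tau y|^{\sigma_2}}\,dy\le e^{C\tau^{-q}}w_R(\omega),
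$$
where $q=\sigma_1\sigma_2/(\sigma_2-\sigma_1)$. The function $v=2\Re\sum_{\omega\in\Omega}d_\omega g_\omega$ has the required properties.
\end{proof}

\end{document}
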